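\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[top=25mm, bottom=30mm, left=30mm, right=30mm]{geometry}
\newtheorem{Def}{\bf Definition}[subsection]
\newtheorem{Thm}[Def]{\bf Theorem}
\newtheorem{Lem}[Def]{\bf Lemma}
\newtheorem{Cor}[Def]{\bf Corollary}
\newtheorem{Pro}[Def]{\bf Proposition}
\newtheorem{ThmA}{\bf Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newtheorem{CorA}[ThmA]{\bf Corollary}
\newcommand{\ovt}{\mathbin{\bar{\otimes}}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\w}{\mathrm{w}}
\newcommand{\op}{^{\rm op}}
\title{\bf Refinement and cancellation for tensor products of full factors of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove factorization theorems for full factors of arbitrary type whose tensor components are not prescribed in advance. The hypothesis is a finiteness condition, called finite width, which holds for every full subfactor with expectation of a tensor product of free quantum group factors. A factor of finite width can be cancelled from tensor products with arbitrary full factors. Any two of its tensor decompositions have a common refinement after tensoring with the amenable $\rm III_1$ factor $R_\infty$, and its tensor product with $R_\infty$ factors uniquely into semiprime factors absorbing $R_\infty$. In the proof, we first show that the flips of two decompositions commute modulo inner automorphisms. We then construct the common refinement as an inductive limit.
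\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A factor which is not of type I is \textit{prime} if each of its decompositions $P\ovt Q$ has a type I component. The first prime factors were free group factors \cite{Po83}\cite{Ge96}\cite{Oz03}. Answering a question of Ge, Ozawa and Popa \cite{OP03} showed that a tensor product of free group factors determines its components. Isono \cite{Is14} obtained such a result for free quantum group factors, which are often of type III. Many further classes were treated later, for instance in \cite{HI15}\cite{Is16}\cite{Is17}\cite{IM19}.

These theorems start from a tensor product of special factors, and show that no other decomposition can cut any of them in two. They say little about a factor which is not given in this form. For example, for a subfactor of a tensor product of free quantum group factors, \cite[Theorem A]{Is14} bounds the number of non-amenable components, but does not relate two different decompositions. The underlying general questions are the following.
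\begin{itemize}
\item Do two tensor decompositions of a factor have a common refinement?
\item Does $A\ovt B\simeq A\ovt D$ imply that $B$ and $D$ are stably isomorphic?
\end{itemize}
For general full factors, Isono and Marrakchi \cite{IM19} proved that there are only countably many decompositions up to stable unitary conjugacy. They also found full factors without any prime factorization, so a factorization theorem needs some finiteness assumption.

We use the following one. A subfactor $F\subset N$ is a \textit{tensor factor} if $N=F\ovt(F'\cap N)$. We write $F\preceq G$ if $F$ can be unitarily conjugated into $G$ after stabilization (see Subsection \ref{tf}). The \textit{width} $\w(A)$ of a full factor $A$ is the supremum of the numbers $n$ for which there are a full factor $L$ and mutually commuting tensor factors $F_1,\ldots,F_n$ of $A\ovt L$ with $F_j\not\preceq L$ for all $j$. A \textit{factor of finite width} always means a full factor with $\w(A)<\infty$. Width one is the analogue of Euclid's lemma introduced in \cite[Section 5]{Is14}, restricted to full factors.

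Our main result answers both questions in finite width, the first one up to tensoring with the amenable $\rm III_1$ factor $R_\infty$. There is no restriction on types and no assumption on states.

\begin{ThmA}\label{A}
Let $A$ and $C$ be factors of finite width, and let $B$ and $D$ be arbitrary full factors. Assume that $A\ovt B$ and $C\ovt D$ are stably isomorphic.
\begin{itemize}
\item[$(1)$] There are factors $X,Y,Z,W$ such that
\begin{align*}
A\ovt R_\infty&\simeq X\ovt Y, & B\ovt R_\infty&\simeq Z\ovt W,\\
C\ovt R_\infty&\simeq X\ovt Z, & D\ovt R_\infty&\simeq Y\ovt W.
\end{align*}
\item[$(2)$] If $A$ and $C$ are stably isomorphic, then so are $B$ and $D$.
\end{itemize}
\end{ThmA}

A non-amenable factor is \textit{semiprime} if it is not a tensor product of two non-amenable factors. Refinement and cancellation lead to a unique factorization theorem.

\begin{ThmA}\label{B}
Let $A$ be a factor of finite width which is not of type $\rm I$. Then $A\ovt R_\infty$ is a tensor product of at most $\w(A)$ semiprime factors $X^i$ satisfying $X^i\simeq X^i\ovt R_\infty$. These factors are unique up to order and isomorphism. In particular, if $A^{\ovt k}$ and $B^{\ovt k}$ are stably isomorphic for a factor $B$ and some $k\geq1$, then so are $A$ and $B$.
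\end{ThmA}

We also obtain a criterion for a theorem of Ozawa--Popa type which involves only one component at a time.

\begin{CorA}\label{C}
Let $P$ be a factor of finite width which is not of type $\rm I$. The following conditions are equivalent.
\begin{itemize}
\item[$\rm (i)$] The factor $P\ovt R_\infty$ is semiprime.
\item[$\rm (ii)$] If $P\ovt B=C\ovt D$ is full and $C$ has finite width, then $P\preceq C$ or $P\preceq D$.
\item[$\rm (iii)$] Condition {\rm (ii)} holds when $B,C,D$ are all stably isomorphic to $P$.
\end{itemize}
Every tensor factor of a finite tensor product of such factors is stably unitarily conjugate to a subproduct.
\end{CorA}

The next theorem shows that these results apply to all the full subfactors mentioned above.

\begin{ThmA}\label{D}
Let each of $Q_1,\ldots,Q_n$ be the von Neumann algebra of a free unitary quantum group $A_u(F)$, of a free orthogonal quantum group $A_o(F)$ with $F\bar F=\pm1$, or of a hyperbolic group. Let $R$ be an amenable von Neumann algebra. Then every full factor $A\subset Q_1\ovt\cdots\ovt Q_n\ovt R$ with a faithful normal conditional expectation satisfies $\w(A)\leq n$.
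\end{ThmA}

This covers, whenever they are full factors, centralizers of product Haar states, fixed point algebras of compact group actions, and algebras of arbitrary subgroups of products of hyperbolic groups.

Following \cite{IM19}, we study a tensor factor of $M$ through its flip on $M\ovt M$. If the flips of two decompositions commute in a suitable sense, we enlarge $B$ to an amenable factor while keeping both decompositions. This produces $X$ and $Y$, and works for arbitrary factors (Theorem \ref{refinement}). If the flips do not commute in this sense, we split off arbitrarily many commuting tensor factors, contradicting finite width.

Two problems are not settled here: whether Theorem \ref{A}(1) holds without the assumption on width, and when $R_\infty$ can be omitted from it.

\bigskip

All von Neumann algebras in the paper have separable predual. Type I factors are regarded as full.

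%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{\bf Tensor factors and intertwining}\label{tf}

For a tensor factor $F$ of a factor $N$, put $F^c:=F'\cap N$. We use the following facts freely.
\begin{itemize}
\item If $F\subset L\subset N$, then $L=F\ovt(F'\cap L)$ \cite{GK95}. In particular, commuting tensor factors generate their tensor product, which is again a tensor factor.
\item A tensor product of two factors is full if and only if both are full \cite{Co76}\cite{HMV16}.
\item For every amenable factor $R$, we have $R\ovt R_\infty\simeq R_\infty$ \cite{Co76}\cite{Ha85}.
\end{itemize}

In a tensor power of $N$, a subscript indicates the copy in which a subalgebra lies. The \textit{flip} $\sigma_F\in\mathrm{Aut}(N_1\ovt N_2)$ exchanges $F_1$ and $F_2$ and is the identity on $F^c_1\ovt F^c_2$. The flip between the $i$-th and $j$-th copies is written $\sigma_F^{ij}$. For commuting tensor factors we have $\sigma_{F\ovt G}=\sigma_F\sigma_G$.

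We denote weak containment of bimodules by $\prec$. Let $F$ and $G$ be tensor factors of $N$, and let $\langle N,G\rangle=G\ovt\B(L^2(G^c))$ be the basic construction. We write $F\preceq G$ if $L^2(F)\subset L^2\langle N,G\rangle$ as $F$-bimodules, and $F\sim G$ if $F\preceq G\preceq F$. We write $F\lessdot G$ if $L^2(F)\prec L^2\langle N,G\rangle$ as $F$-bimodules. The latter holds exactly when there is a possibly non-normal conditional expectation from $\langle N,G\rangle$ onto $F$ \cite[Theorem 2.1]{IM19}.

The next proposition goes back to \cite[Proposition 12]{OP03}. For this form, see \cite[Proposition 6.3]{HMV16} and \cite[Section 3 and Lemma 5.2]{IM19}.

\begin{Pro}\label{intertwine}
Let $F$ and $G$ be tensor factors of $N$.
\begin{itemize}
\item[$\rm (i)$] We have $F\preceq G$ if and only if $G^c\preceq F^c$. If $F,G,F^c,G^c$ are infinite, this holds if and only if $uFu^*\subset G$ for a unitary $u\in N$.
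\item[$\rm (ii)$] We have $F\sim G$ if and only if $\sigma_F\sigma_G$ is inner, if and only if $F$ and $G$ are stably unitarily conjugate. If $F,G,F^c,G^c$ are infinite, they are then unitarily conjugate.
\item[$\rm (iii)$] If $F$ is full and $F\lessdot G$, then $F\preceq G$.
\end{itemize}
\end{Pro}

Adding type I components changes neither these relations nor the statements of our theorems. So we assume that the components of all given decompositions are infinite. We write
\begin{equation*}
F\perp G\quad\text{if}\quad F\preceq G^c.
\end{equation*}
This relation is symmetric. It means that, after stabilization, a unitary conjugate of $F$ commutes with $G$.

\begin{Lem}\label{rules}
The following statements hold for tensor factors of $N$.
\begin{itemize}
\item[$\rm (i)$] The relations $\preceq$, $\sim$ and $\perp$ do not change when $N$ is replaced by $N\ovt L$ for a factor $L$.
\item[$\rm (ii)$] If $G$ and $H$ commute, $F\perp G$ and $F\perp H$, then $F\perp G\ovt H$.
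\item[$\rm (iii)$] Finitely many mutually orthogonal tensor factors have mutually commuting unitary conjugates, after stabilization.
\item[$\rm (iv)$] If $F$ is full and $G$ is amenable, then $F\perp G$.
\end{itemize}
\end{Lem}
\begin{proof}
In (i), the $F$-bimodules in the definitions are replaced by multiples of themselves. For (ii), stabilize and conjugate $F$ into $G^c$. Then $F$ and $H$ are tensor factors of $G^c$, and they are orthogonal there by (i). So $F$ can be conjugated inside $G^c$ to commute with $H$. Statement (iii) follows from (ii) by induction. In (iv) we have $F\lessdot G^c$, and Proposition \ref{intertwine}(iii) applies.
\end{proof}

Because of (i), we often do not specify the ambient factor.

\subsection{\bf Width}

\begin{Lem}\label{width}
Let $A$ and $L$ be full factors.
\begin{itemize}
\item[$\rm (i)$] In a family of mutually orthogonal tensor factors of $A\ovt L$, at most $\w(A)$ members are not orthogonal to $A$.
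\item[$\rm (ii)$] We have $\w(A\ovt L)=\w(A)+\w(L)$. Also $\w(A)=0$ if and only if $A$ is of type $\rm I$.
\end{itemize}
\end{Lem}
\begin{proof}
Statement (i) follows from Lemma \ref{rules}(iii). A tensor factor which is not orthogonal to $A\ovt L$ is not orthogonal to one of $A$ and $L$, so $\w$ is subadditive. The reverse inequality follows by taking the tensor product of two ambient factors. Finally, a type I tensor factor is orthogonal to every tensor factor, while $A\perp A$ means $A\preceq\mathbb{C}$, which forces $A$ to be of type I.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Compatibility of tensor decompositions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first introduce a compatibility condition for two decompositions of an arbitrary factor. We then prove that it is automatic for tensor factors of finite width.

\subsection{\bf Commuting flips}

Let $M=A\ovt B=C\ovt D$. Take copies $C_1,C_2,\ldots$ of $C$ and $D_1,D_2,\ldots$ of $D$, and consider the tensor product of finitely many of them. Each $C_i\ovt D_j$ is a copy of $M$, so it has a decomposition
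\begin{equation*}
C_i\ovt D_j=A_{ij}\ovt B_{ij}.
\end{equation*}
Permutations of the $C_i$ and of the $D_j$ give automorphisms which permute these subalgebras.

\begin{Pro}\label{compatible}
The following conditions are equivalent.
\begin{itemize}
\item[$\rm (i)$] $A_{11}\perp B_{12}$.
\item[$\rm (ii)$] $A_{11}\perp B_{21}$.
\item[$\rm (iii)$] $\sigma_C(A\ovt A)\sim A\ovt A$.
\item[$\rm (iv)$] $\sigma_A(C\ovt C)\sim C\ovt C$.
\end{itemize}
If they hold, then $\sigma_A,\sigma_B,\sigma_C,\sigma_D$ commute in $\mathrm{Out}(M\ovt M)$.
\end{Pro}
\begin{proof}
Assume (i). Exchanging $D_1$ and $D_2$, we also have $B_{11}\perp A_{12}$. Inside
\begin{equation*}
C_1\ovt D_1\ovt D_2=A_{12}\ovt B_{12}\ovt D_1,
\end{equation*}
we can therefore find a conjugate $A_*\subset A_{12}\ovt D_1$ of $A_{11}$ and a conjugate $B_*\subset B_{12}\ovt D_1$ of $B_{11}$. Since $A_{11}$ and $B_{11}$ commute, $A_*\perp B_*$. Let $\pi$ exchange $C_1$ with $C_2$ and $D_2$ with $D_3$. The isomorphism
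\begin{equation*}
\id\otimes\pi\otimes\id\colon A_{12}\ovt B_{12}\ovt D_1\longrightarrow A_{12}\ovt B_{23}\ovt D_1
\end{equation*}
fixes $A_*$ and agrees with $\pi$ on $B_*$. Hence $A_*\perp\pi(B_*)$. As $\pi(B_*)\sim\pi(B_{11})=B_{21}$, we get (ii). The converse follows by exchanging $C$ and $D$.

We have $\sigma_C(A_{11}\ovt A_{22})=A_{21}\ovt A_{12}$. If (i) and (ii) hold, then $A_{21}$ and $A_{12}$ are orthogonal to $B_{11}$ and $B_{22}$. So $A_{21}\ovt A_{12}\preceq A_{11}\ovt A_{22}$ by Lemma \ref{rules}(ii). Applying $\sigma_C$ gives the reverse relation, hence (iii). Conversely, (iii) implies (i) because $A_{21}\ovt A_{12}$ commutes with $B_{12}$.

For the remaining assertions we use an observation. Let $\gamma\in\mathrm{Aut}(M^{\ovt k})$ satisfy $\gamma(A^{\ovt k})\sim A^{\ovt k}$, and let $\delta=\delta_A\otimes\delta_B$ be a permutation of the copies of $M$ which commutes with $\gamma$. Modulo an inner automorphism, $\gamma=\alpha\otimes\beta$ on $A^{\ovt k}\ovt B^{\ovt k}$. So the tensor product of commutators $[\alpha,\delta_A]\otimes[\beta,\delta_B]$ is inner, and hence $[\alpha,\delta_A]$ is inner. Thus $\gamma$ commutes with $\delta_A\otimes\id$ modulo inner automorphisms.

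Assume (iii). With $\gamma=\sigma_C$ and $\delta=\sigma_M$, the observation gives the last assertion of the proposition. Next take $k=4$, $\gamma=\sigma_C^{13}\sigma_C^{24}$ and $\delta=(12)(34)$. Regard $M^{\ovt4}$ as the square of $M_1\ovt M_2$. Then $\gamma$ is the flip of $C\ovt C$, and its conjugate by $\sigma_A^{12}\sigma_A^{34}$ is the flip of $\sigma_A(C\ovt C)$. They agree modulo inner automorphisms, so (iv) follows from Proposition \ref{intertwine}(ii). By symmetry, (iv) implies (iii).
\end{proof}

\begin{Def}\upshape
We say $A$ and $C$ are \textit{compatible} if these conditions hold. In this case $\sigma_C(A_2)$ is unitarily conjugate to a tensor factor $E_C$ of $A_1\ovt A_2$. We call $E_C$, which is determined up to $\sim$, the \textit{shadow} of $C$ in $A$.
\end{Def}

Compatibility is symmetric. It does not depend on the ambient factor, and it is preserved when either factor is replaced by its commutant or by a unitary conjugate. If $C\perp A$, then $C$ is compatible with $A$. By (iii), if $C$ and $C'$ commute and two of $C$, $C'$, $C\ovt C'$ are compatible with $A$, then so is the third.

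\begin{Lem}\label{shadow}
If $C$ is compatible with $A$, then $C\perp A$ if and only if $E_C\perp A_1$.
\end{Lem}
\begin{proof}
We have $C_1\ovt D_2=\sigma_C(A_2)\ovt\sigma_C(B_2)$. Both $D_2$ and $\sigma_C(B_2)$ are orthogonal to $A_1$, so Lemma \ref{rules}(ii) applies.
\end{proof}

\subsection{\bf Location of tensor factors of finite width}

The next lemma is the key step. It shows that incompatibility passes from the pair $(A,C)$ to a pair of copies of $A$.

\begin{Lem}\label{descent}
Let $M=A\ovt B=C\ovt D$ be full and assume $\w(C)<\infty$. If $A_{11}$ and $A_{12}$ are compatible, then $A$ and $C$ are compatible.
\end{Lem}
\begin{proof}
Fix $m\geq\w(C)+2$ and put $N:=C_1\ovt D_1\ovt\cdots\ovt D_m$, $A^j:=A_{1j}$ and $B^j:=B_{1j}$. By assumption and symmetry, the $A^j$ are mutually compatible. Let $\widetilde N$ be a second copy of $N$, and let $\sigma_k\in\mathrm{Aut}(N\ovt\widetilde N)$ be the flip of $A^k$.

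For $k\neq j$, the factor $\sigma_k(A^j)$ is conjugate to a tensor factor $X^j$ of $A^j\ovt\widetilde A^j$. We can take $X^j$ independent of $k$. Indeed, for $k,l\neq j$, the automorphism which exchanges $D_k$ and $D_l$ in both $N$ and $\widetilde N$ is the identity on $A^j\ovt\widetilde A^j$, and sends $\sigma_k(A^j)$ to $\sigma_l(A^j)$. Since $\sigma_k(A^j)$ commutes with $\sigma_k(\widetilde A^k)=A^k$, we obtain
\begin{equation*}
X^j\perp A^k\quad\text{for all }k\neq j.
\end{equation*}

Now use a separate copy $N^{(j)}$ of $\widetilde N$ for each $j$, so that $X^j\subset A^j\ovt N^{(j)}$ inside $N\ovt N^{(1)}\ovt\cdots\ovt N^{(m)}$. For $k\neq j$, the factor $X^j$ is orthogonal to $A^k$ and to $N^{(k)}$, hence to $X^k$. By Lemma \ref{width}(i), there is $j$ with $X^j\perp C_1$.

Fix this $j$ and some $k\neq j$, and return to $N\ovt\widetilde N$. As $X^j$ commutes with $D_k$, it is orthogonal to $C_1\ovt D_k$, which contains $B^k$. Thus $\sigma_k(A^j)\perp B^k$. Moreover $\sigma_k(\widetilde A^j)\subset A^k\ovt\widetilde N$ commutes with $B^k$. Therefore $B^k$ is orthogonal to $\sigma_k(A^j\ovt\widetilde A^j)\sim A^j\ovt\widetilde A^j$. This gives $A_{1j}\perp B_{1k}$, which is condition (i) of Proposition \ref{compatible}.
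\end{proof}

We say a factor is \textit{admissible} if it is a tensor factor of $L\ovt R_\infty$ for some full factor $L$.

\begin{Thm}\label{location}
Any two tensor factors $A$ and $C$ of finite width in an admissible factor $M$ are compatible.
\end{Thm}
\begin{proof}
By Lemma \ref{rules}(iv), a full tensor factor of $L\ovt R_\infty$ can be conjugated into $L$. So we may assume that $M$ is full.

Suppose $A$ and $C$ are not compatible. We construct full factors $M^{(k)}$ containing $A$ as a tensor factor, and mutually commuting tensor factors $G^1,\ldots,G^k,F^k$ of $M^{(k)}$, such that
\begin{itemize}
\item no $G^i$ is orthogonal to $A$;
\item $F^k$ has finite width and is not compatible with $A$.
\end{itemize}
Start with $M^{(0)}:=M$ and $F^0:=C$. At step $k$, use the double index notation for the two decompositions $M^{(k)}=A\ovt A^c=F^k\ovt(F^k)^c$. Put
\begin{equation*}
M^{(k+1)}:=F^k\ovt(F^k)^c_1\ovt(F^k)^c_2,\qquad F^{k+1}:=A_{12},\qquad G^{k+1}:=(A^c)_{12},
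\end{equation*}
and identify $M^{(k)}$ with $F^k\ovt(F^k)^c_1$, so that $A=A_{11}$.

Since $F^k$ is not compatible with $A$, the factor $G^{k+1}$ is not orthogonal to $A$. By Lemma \ref{descent}, $F^{k+1}$ is not compatible with $A$, and it has finite width because it is isomorphic to $A$. Both new factors lie in $F^k\ovt(F^k)^c_2$, so they commute with $G^1,\ldots,G^k\subset(F^k)^c_1$. This completes the construction. For $k>\w(A)$ we get a contradiction.
\end{proof}

\begin{Cor}\label{location2}
Let $M$ have finite width and let $A$ be a tensor factor of $M$. Then $A$ is compatible with every tensor factor $G$ of $M\ovt R_\infty$.
\end{Cor}
\begin{proof}
In the square of $M\ovt R_\infty$ we have $G_1\ovt G^c_2=\sigma_G(M_2)\ovt\sigma_G((R_\infty)_2)$. The factor $\sigma_G(M_2)$ is compatible with $A_1$ by the theorem. The factors $\sigma_G((R_\infty)_2)$ and $G_2^c$ are orthogonal to $A_1$. Hence $G_1$ is compatible with $A_1$.
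\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Factorization results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{\bf Amenable extensions}

No fullness is assumed in this subsection. The extensions constructed here need not admit conditional expectations onto the original factor.

\begin{Pro}\label{extension}
Let $M=A\ovt B=C^1\ovt\cdots\ovt C^m$ be a factor, and assume that each $C^j$ is compatible with $A$. Then $M$ is contained in a factor
\begin{equation*}
A\ovt R=X^1\ovt\cdots\ovt X^m,
\end{equation*}
where $R$ is an amenable factor, $B\subset R$, and $C^j\subset X^j$ for all $j$. Each subproduct of the $X^j$ is compatible with $A$, and has the same shadow as the corresponding subproduct of the $C^j$.
\end{Pro}
\begin{proof}
Put $\gamma:=\prod_{j\geq2}\sigma_{C^j}^{1j}\in\mathrm{Aut}(M^{\ovt m})$. It moves the factor $C^j$ of the first copy to the $j$-th copy. By compatibility, there is a unitary $u\in M^{\ovt m}$ with
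\begin{equation}\label{eq u}
\gamma(A^{\ovt m})=uA^{\ovt m}u^*.
\end{equation}

We first construct one step of a tower. Let $K:=L^2(A)\otimes L^2(B)\otimes L^2(B)$ be the $M$-bimodule which is standard for $A$ and coarse for $B$. The isomorphism class of the $M^{\ovt m}$-bimodule $K^{\otimes m}$ does not change when both actions are twisted by an inner automorphism, or by an automorphism of the form $\alpha\otimes\beta$ on $A^{\ovt m}\ovt B^{\ovt m}$. By (\ref{eq u}), it does not change under the twist by $\gamma$.

Restricting both actions to the first copy of $M$, we get two descriptions of one $M$-bimodule on $K^{\otimes m}$. In the first, $M$ acts on the first leg. In the second, $C^j$ acts on the $j$-th leg for each $j$. Let $M^{(1)}\supset M$ be the commutant of the right action. The two descriptions give
\begin{equation*}
M^{(1)}=A\ovt B^{(1)}=C^{1,1}\ovt\cdots\ovt C^{m,1}.
\end{equation*}
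Here $C^{j,1}\supset C^j$ is the commutant of the right $C^j$-action on $K$, and
\begin{equation*}
B^{(1)}=\B(L^2(B))\ovt B\ovt\B(K^{\otimes(m-1)}).
\end{equation*}
The original $B$ lies in the type I subfactor $I^{(0)}:=\B(L^2(B))$ of $B^{(1)}$.

The automorphism $\gamma^{(1)}$ defined by the new decomposition extends $\gamma$. So (\ref{eq u}) remains true, with the same unitary $u$. We can thus iterate, and get increasing sequences
\begin{equation*}
M^{(n)}=A\ovt B^{(n)}=C^{1,n}\ovt\cdots\ovt C^{m,n},\qquad B^{(n)}\subset I^{(n)}\subset B^{(n+1)},
\end{equation*}
with type I factors $I^{(n)}$. Taking relative commutants in (\ref{eq u}), we have for all $n$
\begin{equation}\label{eq B}
\gamma^{(n)}\big((B^{(n)})^{\ovt m}\big)=u(B^{(n)})^{\ovt m}u^*.
\end{equation}

An infinite tensor product of Hilbert spaces gives an irreducible representation of $\bigcup_nI^{(n)}=\bigcup_nB^{(n)}$ on a Hilbert space $H$, normal on each $I^{(n)}$. Let $\pi$ be the resulting representation of $\bigcup_nM^{(n)}$ on $L^2(A)\otimes H$. It is normal on each $M^{(n)}$ and generates a factor. The algebras $X^j:=\pi(\bigcup_nC^{j,n})''$ commute and generate this factor, so they are factors. Define another representation by
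\begin{equation*}
\rho(x):=\pi^{\otimes m}\big(\gamma^{(n)}(x\otimes1\otimes\cdots\otimes1)\big)\qquad(x\in M^{(n)}).
\end{equation*}
It is normal on each $M^{(n)}$, and it generates $X^1\ovt\cdots\ovt X^m$.

On the other hand, put $U:=\pi^{\otimes m}(u)$. By (\ref{eq u}) and (\ref{eq B}),
\begin{equation*}
U^*\rho(A)U\subset\B(L^2(A)^{\otimes m})\otimes1,\qquad U^*\rho(B^{(n)})U\subset1\otimes\B(H^{\otimes m}).
\end{equation*}
Hence the algebra generated by $\rho$ is also $\rho(A)\ovt R$, where $R:=\rho(\bigcup_nI^{(n)})''$. This $R$ is a factor, and it is amenable as the closure of an increasing union of type I factors.

Finally, the flip of a subproduct of the $X^j$ extends the flip of the corresponding subproduct of the $C^j$. This gives the last assertion.
\end{proof}

\begin{Thm}\label{refinement}
Let $M=A\ovt B=C\ovt D$ be any factor. If $A$ and $C$ are compatible, then the conclusion of Theorem {\rm \ref{A}(1)} holds.
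\end{Thm}
\begin{proof}
Apply Proposition \ref{extension} twice, the second time with $A$ and $B$ exchanged. We get
\begin{equation*}
M_1\subset A_1\ovt R=X\ovt Y,\qquad M_2\subset S\ovt B_2=Z\ovt W,
\end{equation*}
where $R$ and $S$ are amenable, $C_1\subset X$, $D_1\subset Y$, $C_2\subset Z$ and $D_2\subset W$. Since $A_1\ovt B_2=\sigma_B(M_1)$, the tensor product of the two extensions is
\begin{equation*}
\sigma_B(C_1)\ovt\sigma_B(D_1)\ovt R\ovt S=(X\ovt Z)\ovt(Y\ovt W).
\end{equation*}
By compatibility, there is a unitary $v\in M_1\ovt M_2$ such that $\Ad v\circ\sigma_B$ preserves $C_1\ovt C_2$, and hence also $D_1\ovt D_2$. Thus $X\ovt Z$ contains the tensor factor $v\sigma_B(C_1)v^*$, and $Y\ovt W$ contains $v\sigma_B(D_1)v^*$. It follows that
\begin{equation*}
X\ovt Z\simeq C\ovt T,\qquad Y\ovt W\simeq D\ovt T',\qquad T\ovt T'\simeq R\ovt S
\end{equation*}
for some factors $T$ and $T'$, which must be amenable. It remains to tensor each of $X,Y,Z,W$ with $R_\infty$.
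\end{proof}

\subsection{\bf Proof of Theorem \ref{A}}

Statement (1) follows from Theorems \ref{location} and \ref{refinement}. For statement (2) we use an exchange argument, in the spirit of the classical Krull--Schmidt theorem. It needs the following automorphism.

\begin{Lem}\label{swap}
Let $M=A\ovt B=C\ovt D$ with $A$ and $C$ compatible. There are an automorphism $\mu$ of $A_2\ovt D_1$ and a unitary $v\in M_1\ovt M_2$ such that $\mu=\Ad v\circ\sigma_D$ on $A_2$.
\end{Lem}
\begin{proof}
Put $\nu:=\sigma_D\sigma_B=\sigma_D\sigma_A\sigma_M$, which agrees with $\sigma_D$ on $A_2$. The factor $\nu(A_2)$ commutes with $C_1$ and is orthogonal to $B_2$. Since the flips commute modulo inner automorphisms,
\begin{equation*}
\nu(D_1)=\sigma_D\sigma_A(D_2)\sim\sigma_A\sigma_D(D_2)=\sigma_A(D_1).
\end{equation*}
The last factor commutes with $B_2$ and is orthogonal to $C_1$. By Lemma \ref{rules}(ii), we get $\nu(A_2\ovt D_1)\preceq A_2\ovt D_1$. As $\nu^2$ is inner, the reverse relation also holds. So some $\Ad v\circ\nu$ restricts to an automorphism of $A_2\ovt D_1$.
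\end{proof}

The next theorem contains Theorem \ref{A}(2). We will need its extra generality in the proof of Theorem \ref{B}.

\begin{Thm}\label{cancel}
Let $A,B,D$ be infinite factors such that $A$ has finite width and $M:=A\ovt B$ is admissible. If $M\simeq A\ovt D$, then $B\simeq D$.
\end{Thm}
\begin{proof}
Say an embedding $\phi\colon A\to M$ is \textit{good} if $\phi(A)$ is a tensor factor whose relative commutant is isomorphic to $D$. A good embedding exists by assumption. Consider a good embedding $\phi$, together with mutually orthogonal tensor factors $E^1,\ldots,E^k$ of $A\ovt A^{\ovt k}$, such that
\begin{equation}\label{eq fixed}
E^j\not\perp A\quad\text{and}\quad(\phi\otimes\id)(E^j)\sim E^j\ \text{ in }M\ovt M^{\ovt k}\qquad(j=1,\ldots,k).
\end{equation}
Here $A$ means the leftmost copy. By Lemma \ref{width}(i) we have $k\leq\w(A)$, so we can choose these data with $k\geq0$ maximal. Write $C:=\phi(A)$ and identify $D$ with $C^c$. By Theorem \ref{location}, $A$ is compatible with $C$ and $D$.

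We claim that $A\perp D$. Suppose not. Write $M_1:=M$, take two new copies $M_2$ and $M_3$, and put $L:=M^{\ovt k}\ovt M_2$. Let $\mu\in\mathrm{Aut}(A_3\ovt D_1)$ be given by Lemma \ref{swap} for the copies $1$ and $3$. Let $\Theta\colon A_3\ovt D_1\to M_1$ be the isomorphism with $\Theta(a_3d)=\phi(a)d$. Then
\begin{equation*}
\psi(a):=\Theta(\mu(a_3))\qquad(a\in A)
\end{equation*}
is a good embedding. Extend all these maps by the identity on $L$. For a tensor factor $E$ of $A_1\ovt L$, let $\widetilde E$ be its copy in $A_3\ovt L$. By Lemmas \ref{swap} and \ref{rules}(i), for every tensor factor $G$ of $A_3\ovt D_1\ovt L$,
\begin{equation}\label{eq transfer}
\sigma_D^{13}(\widetilde E)\sim G\quad\Longrightarrow\quad\psi(E)\sim\Theta(G).
\end{equation}

For $j\leq k$, we have $E^j\sim\phi(E^j)\subset C_1\ovt L$. So $\widetilde E^j$ has a conjugate in $C_3\ovt L$, on which $\sigma_D^{13}$ is the identity. Thus (\ref{eq transfer}) applies with $G=\widetilde E^j$, and gives $\psi(E^j)\sim\phi(E^j)\sim E^j$.

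Now let $E^{k+1}\subset A_1\ovt A_2$ be the shadow of $D$. It is conjugate to
\begin{equation*}
V:=\sigma_D^{12}(A_2)\subset D_1\ovt C_2.
\end{equation*}
We have $\sigma_D^{13}(\widetilde E^{k+1})\sim\sigma_D^{13}\sigma_D^{23}(A_2)=V$, and $\Theta$ is the identity on $D_1\ovt L$. So (\ref{eq transfer}) gives $\psi(E^{k+1})\sim V\sim E^{k+1}$. For $j\leq k$, the factor $E^j$ is orthogonal to $D_1$ and commutes with $C_2$, hence is orthogonal to $E^{k+1}$. Finally $E^{k+1}\not\perp A_1$ by Lemma \ref{shadow}. So $\psi$ and $E^1,\ldots,E^{k+1}$ satisfy (\ref{eq fixed}), which contradicts the maximality of $k$.

The claim gives a unitary $u\in M$ with $uAu^*\subset C$. Write $C=uAu^*\ovt T$. Since $C\simeq A$ has finite width, Lemma \ref{width}(ii) shows that $T$ is of type I. Hence $B\simeq T\ovt D\simeq D$.
\end{proof}

\subsection{\bf Proofs of Theorem \ref{B} and Corollary \ref{C}}

Let $A$ have finite width and put $N:=A\ovt R_\infty$. By Corollary \ref{location2}, every tensor factor $X$ of $N$ is compatible with $A$. By Lemmas \ref{rules}(iv) and \ref{shadow},
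\begin{equation}\label{eq amenable}
X\text{ is amenable}\iff X\perp A\iff E_X\perp A_1.
\end{equation}

\begin{Lem}\label{same shadow}
Let $X$ and $Y$ be tensor factors of $N$ such that $\sigma_X(A_2)$ is orthogonal to $Y_1^c$ and to $Y_2$. Then $X\ovt R_\infty\simeq Y\ovt R_\infty$. This applies in particular if $X$ and $Y$ have the same shadow.
\end{Lem}
\begin{proof}
The factor $\sigma_X(A_2)$ commutes with $X_1^c$ and is orthogonal to $Y_2$. So $X_1\ovt Y_2^c=E\ovt S$ for a conjugate $E$ of $\sigma_X(A_2)$ and a factor $S$. Applying $\sigma_N$ to the other assumption, we get $\sigma_X(A_1)\perp Y_2^c$. As $\sigma_X(A_1)$ commutes with $X_1$, it is orthogonal to $S$. Thus $S$ is orthogonal to $\sigma_X(A_1\ovt A_2)\sim A_1\ovt A_2$, and so $S$ is amenable. Now
\begin{equation*}
A\ovt(X\ovt R_\infty)\simeq X\ovt Y^c\ovt Y\simeq A\ovt(S\ovt Y).
\end{equation*}
This factor is admissible, so Theorem \ref{cancel} gives $X\ovt R_\infty\simeq S\ovt Y$. Tensoring with $R_\infty$ proves the first assertion. The second holds because $\sigma_Y(A_2)\subset Y_1\ovt Y_2^c$.
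\end{proof}

We say that tensor factors $X$ and $Y$ of $N$ \textit{meet} if $\sigma_X(A_2)\not\perp Y_1$. This relation is symmetric. Indeed, $Y_1\ovt Y_3^c$ is the tensor product of $\sigma_Y^{13}(A_3)$ and an amenable factor, so by Lemma \ref{rules} the condition is equivalent to $\sigma_X^{12}(A_2)\not\perp\sigma_Y^{13}(A_3)$.

\begin{Lem}\label{meet}
Let $X$ be a tensor factor of $N=Y^1\ovt\cdots\ovt Y^k$ such that $X\ovt R_\infty$ is semiprime. Then $X$ meets exactly one $Y^j$.
\end{Lem}
\begin{proof}
Put $G^j:=\sigma_X(Y^j_2)$. Applying $\sigma_X\sigma_N$, we see that $X$ meets $Y^j$ if and only if $G^j\not\perp A_1$. The $G^j$ generate $X_1\ovt X_2^c$, whose shadow in $A_1$ is that of $X$. By Corollary \ref{location2}, all components of
\begin{equation*}
N\ovt N=G^1\ovt\cdots\ovt G^k\ovt(X_1^c\ovt X_2)
\end{equation*}
are compatible with $A_1$. Apply Proposition \ref{extension} and tensor the last component with $R_\infty$. We obtain a decomposition $A\ovt R_\infty=Z^1\ovt\cdots\ovt Z^k\ovt Z^{k+1}$ with the same shadows. By (\ref{eq amenable}) and Lemma \ref{shadow}, for $j\leq k$ the factor $Z^j$ is non-amenable if and only if $X$ meets $Y^j$. By Lemma \ref{same shadow},
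\begin{equation*}
X\ovt R_\infty\simeq Z^1\ovt\cdots\ovt Z^k\ovt R_\infty.
\end{equation*}
This factor is semiprime, so exactly one of $Z^1,\ldots,Z^k$ is non-amenable.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{B}]
Let $N=X^1\ovt\cdots\ovt X^m$ with all $X^i$ non-amenable. In $N_0\ovt N_1\ovt\cdots\ovt N_m$, the factors $\sigma_{X^i}^{0i}(A_i)$ commute. Each has a conjugate in $A_0\ovt A_i$, and none is orthogonal to $A_0$ by (\ref{eq amenable}). Lemma \ref{width}(i) gives $m\leq\w(A)$. Since $A$ is non-amenable, we can choose such a decomposition with $m\geq1$ maximal. Tensor each component with $R_\infty$. By maximality, the resulting factors are semiprime.

Now let $N=X^1\ovt\cdots\ovt X^m=Y^1\ovt\cdots\ovt Y^k$ be two decompositions into semiprime factors absorbing $R_\infty$. By Lemma \ref{meet}, the relation of meeting is a bijection between the $X^i$ and the $Y^j$. Let $X$ and $Y$ correspond under it. By Lemma \ref{rules}(ii), $X$ does not meet $Y^c$, which says $\sigma_X(A_2)\perp Y^c_1$. In the same way $Y$ does not meet $X^c$, so by symmetry $\sigma_{X^c}(A_2)\perp Y_1$. Applying $\sigma_N$, we get $\sigma_X(A_2)\perp Y_2$. Lemma \ref{same shadow} gives $X\simeq Y$.

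Finally, suppose $A^{\ovt k}$ and $B^{\ovt k}$ are stably isomorphic. Then $B$ has finite width, and uniqueness of the factorization gives $A\ovt R_\infty\simeq B\ovt R_\infty$. Under this isomorphism we have $A\preceq B\preceq A$ by Lemma \ref{rules}(iv). So $A$ and $B$ are stably isomorphic.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{C}]
Assume (i), and let $P\ovt B=C\ovt D$ be as in (ii). By Theorem \ref{location} and Proposition \ref{extension}, there is a decomposition $P\ovt R_\infty=X\ovt Y$ in which $X$ and $Y$ have the shadows of $C$ and $D$. One of them is amenable. By (\ref{eq amenable}) and Lemma \ref{shadow}, $P\perp C$ or $P\perp D$. This proves (ii), which trivially implies (iii).

Assume (iii), and let $P\ovt R_\infty=X\ovt Y$. Since $\sigma_Y(P_2)=\sigma_X(P_1)$, the shadows can be chosen with $P_1\ovt P_2=E_X\ovt E_Y$. Both are isomorphic to $P$, so one of them is orthogonal to $P_1$. By (\ref{eq amenable}), $X$ or $Y$ is amenable.

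For the last assertion, let $C$ be a tensor factor of $P^1\ovt\cdots\ovt P^n$. It has finite width by Lemma \ref{width}(ii). So for each $i$ we have $P^i\preceq C$ or $P^i\preceq C^c$. Let $F$ be the tensor product of the $P^i$ of the first kind. By Lemma \ref{rules}(ii), $F\preceq C$ and $F^c\preceq C^c$. Hence $F\sim C$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Subfactors of tensor products of free quantum group factors}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Each algebra $Q_i$ in Theorem \ref{D}, with its reduced $C^*$-algebra $\mathcal{Q}_i\subset Q_i$, has the following two properties. We use nothing else about it.
\begin{itemize}
\item[(a)] There is a nuclear $C^*$-algebra $\mathcal{C}_i\subset\B(L^2(Q_i))$ which contains $\mathcal{Q}_i$ and commutes with $\mathcal{Q}_i\op$ modulo compact operators.
\item[(b)] There are normal finite rank maps $\phi_k\colon Q_i\to\mathcal{Q}_i$ with $\Lambda:=\sup_k\|\phi_k\|_{\rm cb}<\infty$, which converge to the identity pointwise $\sigma$-weakly.
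\end{itemize}
For free quantum groups, see \cite{Is13}, \cite[Subsection 2.2]{Is14} and \cite{DFY13}. For hyperbolic groups, see \cite{BO08} and \cite{Oz07}.

The argument below is a version of the relative solidity arguments of \cite{Oz03}\cite{PV12}\cite{Is17}. To treat type III subalgebras, we use a theorem of Isono.

\bigskip
\noindent{\bf Weak relative Dixmier property} (\cite{Is25}){\bf.}
\textit{Let $P\subset\mathcal{M}$ be von Neumann algebras with a faithful normal semifinite operator valued weight $T$ from $\mathcal{M}$ to $P$. If $x\in\mathcal{M}$ is positive and $T(x)$ is bounded, then the $\sigma$-weakly closed convex hull of $\{uxu^*\mid u\in\mathcal{U}(P)\}$ intersects $P'\cap\mathcal{M}$.}

\subsection{\bf Location of commuting subalgebras}

Let $A\subset Q:=Q_1\ovt\cdots\ovt Q_n\ovt R$ be as in Theorem \ref{D}, and let $L$ be a full factor. Put
\begin{equation*}
N:=A\ovt L\subset M:=Q\ovt L.
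\end{equation*}
Write $M=Q_i\ovt M^i$, and let $H_i:=L^2\langle M,M^i\rangle=L^2(Q_i)\otimes L^2(M^i)\otimes L^2(Q_i)$. Let $\mathcal{Z}$ be the center of $N'\cap M$. Then $\widehat N:=N\vee\mathcal{Z}\simeq N\ovt\mathcal{Z}$ is with expectation in $M$. For a tensor factor $F$ of $N$, put $\widehat F:=F\ovt\mathcal{Z}$. Let $z_i(F)$ be the largest projection $z\in\mathcal{Z}$ such that
\begin{equation*}
zL^2(M)\prec H_i\quad\text{as $\widehat F$-$M$-bimodules.}
\end{equation*}

\begin{Pro}\label{solid}
If $N=F\ovt G$, then $z_i(F)\vee z_i(G)=1$ for every $i$.
\end{Pro}
\begin{proof}
Put $z:=1-z_i(F)$ and $\mathcal{M}:=\langle M,M^i\rangle=\B(L^2(Q_i))\ovt M^i$. Compose a faithful normal product state $\varphi_F\otimes\varphi_G$ with the expectation onto $N$, and call the result $\varphi$. Let $\xi\in L^2(M)$ be its vector. There are $\varphi$-preserving expectations $E_{\widehat N}$, $E_{\widehat F}$ and $E_{\widehat G}$. Let $p\in\B(L^2(Q_i))$ be the projection onto the vector of a faithful normal state. The dual operator valued weight $T\colon\mathcal{M}\to M$ satisfies $T(apa^*)=aa^*$ for $a\in Q_i$.

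\medskip
\noindent{\bf Step 1.} \textit{If $y\in\widehat F'\cap\mathcal{M}$ is positive, $y=zy$ and $T(y)$ is bounded, then $y=0$.}

The formula $x\xi\mapsto y^{1/2}x(\varphi\circ T)^{1/2}$ defines a bounded $\widehat F$-$M$-bimodule map $V\colon L^2(M)\to H_i$, with $V^*V=T(y)=zT(y)$. Let $q\in\widehat F'\cap M$ be the largest projection such that $qL^2(M)$ embeds in a multiple of $H_i$. It is central in $\widehat F'\cap M$, and this algebra contains $G$ and $N'\cap M$. So $q\in\mathcal{Z}$, and hence $q\leq z_i(F)$. The support of $T(y)$ lies under both $q$ and $z$, so $y=0$.

\medskip
\noindent{\bf Step 2.} \textit{Averaging over $F$.}

Let $\mathcal{S}$ be the convex semigroup of maps $x\mapsto\sum_kv_k^*xv_k$ on $\B(L^2(M))$, where $v_k\in F$ and $\sum_kv_k^*v_k=1$. Let $\Sigma$ be the set of states $\rho$ on $F$ such that $\rho(\cdot)1$ is a pointwise $\sigma$-weak limit of maps in $\mathcal{S}|_F$. It is compact, convex, and stable under composition with $\mathcal{S}$. It is non-empty by Dixmier's theorem. As $F$ is a factor, the $v_k$ can be chosen with ranges under any given non-zero projection. So $\sup_{\rho\in\Sigma}\rho(x)=\max\mathrm{Sp}(x)$ for self-adjoint $x\in F$, and $\Sigma$ contains every state.

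In particular $\varphi_F\in\Sigma$. After taking convex combinations, there is a net $\Psi_\alpha\in\mathcal{S}$ with $\|\rho\circ\Psi_\alpha|_F-\rho(1)\varphi_F\|\to0$ for all $\rho\in F_*$. A pointwise $\sigma$-weak cluster point $\Phi_1$ of this net agrees with $E_{\widehat G}$ on $\widehat N=F\ovt\widehat G$.

Take a strongly dense sequence $(a_k)_{k\geq1}$ in the unit ball of $Q_i$, and put $x_0:=\sum_k2^{-k}a_kpa_k^*$. This is a strictly positive element of $\K(L^2(Q_i))$ with $T(x_0)\leq1$. By lower semicontinuity of $T$, the bound $T(\cdot)\leq 1$ is preserved by $\Phi_1$ and by limits of averages over $\mathcal{U}(\widehat F)$. Apply the weak relative Dixmier property to $z\Phi_1(x_0)z$ and $E_{\widehat F}\circ T$. By Step 1, there is a cluster point $\Phi_2$ of convex combinations of maps $\Ad u$, $u\in\mathcal{U}(\widehat F)$, such that $\Phi_2(z\Phi_1(x_0)z)=0$.

Both $\Phi_1$ and $\Phi_2$ are bimodular over $\widehat G$ and $M\op$. Define
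\begin{equation*}
\omega(x):=\langle\Phi_2\Phi_1(x)z\xi,z\xi\rangle\qquad(x\in\B(L^2(M))).
\end{equation*}
Since $\omega(x_0)=0$, the functional $\omega$ vanishes on $J:=\K(L^2(Q_i))\otimes_{\min}\B(L^2(M^i))$. Moreover
\begin{equation}\label{eq coefficient}
\omega(gy\op)=\langle gz\xi y,z\xi\rangle\qquad(g\in\widehat G,\ y\in M),
\end{equation}
so $\omega$ is normal on $M\op$. On $M$, both $\Phi_1$ and $\Phi_2$ commute with $E_{\widehat N}$. Hence $\omega(x)=\varphi(zE_{\widehat G}(x)z)$ for $x\in M$, and $\omega$ is normal on $M$ as well.

\medskip
\noindent{\bf Step 3.} \textit{On $M\otimes_{\rm alg}M\op$, the functional $\omega$ is continuous for the norm $\|\cdot\|_{H_i}$ of the action on $H_i$.}

Modulo $J$, the nuclear algebra $\mathcal{C}_i$ commutes with $\mathcal{Q}_i\op\otimes_{\min}\B(L^2(M^i))$. Hence $|\omega(t)|\leq\|t\|_{H_i}$ for every $t=\sum_rx_ry_r\op$ with $x_r,y_r\in\mathcal{Q}_i\otimes_{\rm alg}M^i$. For general $x_r,y_r\in M$, put
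\begin{equation*}
t_{k,l}:=\sum_r(\phi_k\otimes\id)(x_r)\,(\phi_l\otimes\id)(y_r)\op.
\end{equation*}
On $H_i$, this operator is the image of $t\in Q_i\ovt\B(L^2(M^i))\ovt Q_i\op$ under $\phi_k\otimes\id\otimes\phi_l\op$. Since $\omega$ is normal on $M$ and on $M\op$, we obtain
\begin{equation*}
|\omega(t)|=\lim_k\lim_l|\omega(t_{k,l})|\leq\Lambda^2\|t\|_{H_i}.
\end{equation*}

Thus the $M$-bimodule defined by $\omega$ is weakly contained in $H_i$. By (\ref{eq coefficient}), it contains $zL^2(M)$ as a $\widehat G$-$M$-bimodule. Hence $z\leq z_i(G)$.
\end{proof}

\subsection{\bf Proof of Theorem \ref{D}}

Let $F^1,\ldots,F^{n+1}$ be mutually commuting tensor factors of $N$. By Proposition \ref{solid}, for fixed $i$ the projections $1-z_i(F^j)$ are mutually orthogonal. So $\sum_j\sum_i(1-z_i(F^j))\leq n$. Consequently, for some $F=F^j$, the projection $z:=\prod_iz_i(F)$ is non-zero.

Since $z$ is central in $\widehat F$, we have $zL^2(M)\prec zH_i$ as $\widehat F$-$M$-bimodules for all $i$. Weak containment is preserved by relative tensor products \cite{AD93}. By induction,
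\begin{equation*}
zL^2(M)\prec zH_1\otimes_M\cdots\otimes_MH_n.
\end{equation*}
The bimodule $H_1\otimes_M\cdots\otimes_MH_n$ is coarse for $Q_1\ovt\cdots\ovt Q_n$ and standard for $R\ovt L$. As $R$ is semidiscrete, it is weakly contained in $L^2(Q)\otimes L^2(L)\otimes L^2(Q)$. As an $N$-bimodule, the latter is contained in a multiple of $L^2\langle N,L\rangle$. Since $zL^2(M)$ contains $L^2(F)$ as an $F$-bimodule, we get $F\lessdot L$ in $N$. Finally $F$ is full, so $F\preceq L$ by Proposition \ref{intertwine}(iii). This proves $\w(A)\leq n$. \qed

\end{document}
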